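\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cj}[1]{\stackrel{#1}{\cong}}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1:} #2\par\smallskip\noindent}

\begin{document}

\title{On Lipschitz conjugacy of linear operators\\ and finite group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Two linear operators on $\R^d$ are Lipschitz conjugate if they differ by a change of coordinates that is bi-Lipschitz near the origin. This is shown to happen precisely if they are topologically conjugate and share certain explicit Jordan data. A similar result holds for H\"older conjugacy. In particular, any two topologically conjugate operators of finite order, including the non-similar pairs of Cappell and Shaneson, are conjugate by a globally bi-Lipschitz map. The key step extends Sullivan's theorem on the existence and uniqueness of Lipschitz structures, without stabilization, to all locally linear actions of finite groups whose fixed sets have no four-dimensional component.
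\end{abstract}

\noindent{\small {\bf Keywords.} Lipschitz conjugacy, nonlinear similarity, Lipschitz structure, locally linear action.}

\noindent{\small {\bf MSC2020.} 15A21, 37C15, 57S17, 57S25.}

\section{Introduction}\label{sec1}

Let $A$, $B$ be linear operators on $X=\R^d$, regarded as dynamical systems in discrete time. Call them {\bf topologically conjugate}, in symbols $A\cj{0}B$, if
\begin{equation}\label{eq11}
h(Ax)=Bh(x)\qquad \forall x\in X
\end{equation}
for some homeomorphism $h$ of $X$ with $h(0)=0$. Call them {\bf Lipschitz conjugate}, $A\cj{1}B$, if $h$ can be chosen so that $h$, $h^{-1}$ are Lipschitz near $0$. Call them {\bf H\"older conjugate}, $A\cj{1^-}B$, if $h$ can be chosen so that $h$, $h^{-1}$ are $\beta$-H\"older near $0$ for every $\beta<1$. If $h$, $h^{-1}$ are differentiable at $0$, then $A$, $B$ are similar. How much of the linear structure survives under less regularity?

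For linear {\em flows}, Berger and Wynne \cite{BW} answer this question completely, and they point out that its discrete-time version is much harder. The difficulty lies with operators of finite order, which can be topologically conjugate without being similar \cite{CS}. The present article shows that this phenomenon of {\em nonlinear similarity\/} persists in full at Lipschitz regularity, and it determines exactly what separates $\cj{1}$ and $\cj{1^-}$ from $\cj{0}$.

To state the results, sort the real Jordan blocks of $A$ as follows. For $r\ge0$ let $A_{[r]}$ be the sum of all blocks whose eigenvalues have modulus $r$. As in \cite{BW}, the {\bf anti-diagonal part} $A_{\sf AD}$ is the sum of all blocks that are not diagonalizable over $\C$. Among the diagonalizable blocks of $A_{[1]}$, those whose eigenvalues are roots of unity form the {\bf periodic part} $A_{\sf per}$, and the others form the {\bf irrational part} $A_{\sf irr}$. All these operators are well defined up to similarity. Say that $A$, $B$ are {\bf Lyapunov similar} if, for every $r>0$ with $r\ne1$, the operators $A_{[r]}$, $B_{[r]}$ have the same size and their determinants have the same sign.

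\begin{theorem}\label{thmA}
For linear operators $A$, $B$ on $X$ the following statements are equivalent:
\begin{enumerate}
\item $A\cj{1}B$;
\item {\rm (\ref{eq11})} holds with a globally bi-Lipschitz homeomorphism $h$ of $X$ that fixes $0$;
\item $A\cj{0}B$, the operators $A$, $B$ are Lyapunov similar, and $A_{\sf AD}$, $B_{\sf AD}$ are similar;
\item $A$, $B$ are Lyapunov similar, $A_{\sf AD}$, $B_{\sf AD}$ are similar, $A_{\sf irr}$, $B_{\sf irr}$ are similar, and $A_{\sf per}\cj{0}B_{\sf per}$.
\end{enumerate}
Moreover, $A\cj{1^-}B$ if and only if $A\cj{0}B$ and $A$, $B$ are Lyapunov similar.
\end{theorem}

The only condition in (iv) that is not plain linear algebra is $A_{\sf per}\cj{0}B_{\sf per}$. This is the subject of de Rham's classical problem \cite{dR}. The condition amounts to similarity for operators of odd order \cite{HsP,MR} and in dimension at most five \cite{CSSW}. In general it is determined by Reidemeister torsion invariants, by the work of Hambleton and Pedersen \cite{HP}. Theorem \ref{thmA} adds nothing to these topological criteria, but it turns each of them into a Lipschitz criterion.

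For comparison, recall the continuous-time result, which goes back to Kawan and Stender \cite{KS} and is contained in \cite[Thm.\ 1.1]{BW}.

\begin{prop}\label{propBW}
Two linear flows on $X$ are Lipschitz conjugate precisely if their generators have the same Lyapunov exponents, counted with multiplicity, as well as similar anti-diagonal parts and similar central parts.
\end{prop}

The central part of an operator $A$ is $A_{[1]}$, so one might expect $A\cj{1}B$ to force the similarity of $A_{[1]}$, $B_{[1]}$. By Theorem \ref{thmA} this expectation fails exactly when $d\ge6$; see Corollary \ref{cor61}. The underlying fact concerns representations of finite groups. Write $P^H$ for the set of points of $P$ that are fixed by a group $H$.

\begin{theorem}\label{thmB}
Let $V$, $V'$ be orthogonal representations of a finite group $G$. Assume that every four-dimensional subspace of the form $V^H$, with $H\le G$, is $G$-invariant. If there is an equivariant homeomorphism $V\to V'$, then there is a globally bi-Lipschitz one.
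\end{theorem}

The assumption holds for every $V$ if $G$ is abelian, and for every $G$ if $\dim V^G\ge4$. Theorem \ref{thmB} in turn follows from the second main result of this article, an equivariant form of Sullivan's theorem. The terms used here are defined in Section \ref{sec2}.

\begin{theorem}\label{thmC}
Let $G$ be a finite group.
\begin{enumerate}
\item Let $h:P\to Q$ be an equivariant homeomorphism of Lipschitz $G$-manifolds whose restriction to every four-dimensional component of every $P^H$, $H\le G$, is locally bi-Lipschitz. Then, for every continuous $\varepsilon:P\to(0,\infty)$, there is an equivariant, locally bi-Lipschitz homeomorphism $h':P\to Q$ with ${\rm dist}\bigl(h'(p),h(p)\bigr)<\varepsilon(p)$ for all $p\in P$.
\item Let $P$ be a locally linear $G$-manifold such that no $P^H$, $H\le G$, has a four-dimensional component. Then $P$ admits the structure of a Lipschitz $G$-manifold. This structure is unique up to equivariant homeomorphisms arbitrarily close to the identity.
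\end{enumerate}
\end{theorem}

For instance, two closed smooth $G$-manifolds without four-dimensional fixed components are equivariantly bi-Lipschitz equivalent as soon as they are equivariantly homeomorphic. No gap hypothesis is needed. The conditions concerning dimension four cannot be dropped; see Remark \ref{rem44}.

For trivial $G$, Theorem \ref{thmC} is due to Sullivan \cite{Su}; see also \cite{TV}. The closest earlier equivariant work is that of Rothenberg and Weinberger \cite{RW}, who announced a {\em stable\/} version, valid after multiplication by a torus with trivial action. For applications of Lipschitz analysis to nonlinear similarity, see also \cite{RoW}. A stable result does not suffice for Theorem \ref{thmA}, because trivial summands cannot in general be cancelled from a nonlinear similarity \cite{CSSW,HP}.

The proof of Theorem \ref{thmC} follows Sullivan's overall plan, which combines local approximation with an extension lemma for embeddings near the identity. His tool, a closed almost parallelizable hyperbolic manifold, is replaced here by an explicit construction. Rescaled copies of one given map and of its inverse are composed according to words of bounded length, and cancellation in a free group makes the local compositions fit together. The construction respects every finite symmetry, and it yields both ingredients of the plan. The remaining steps towards Theorem \ref{thmA} are elementary. They overlap with the work of Kuiper and Robbin \cite{KR} on topological conjugacy, with the study of Lipschitz conjugacy by Cruz \cite{Cruz}, and with \cite{BW,KS}. Short proofs are included, but no priority is claimed for these steps.

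Section \ref{sec2} fixes terminology and records the two substantial results that the proofs of the main theorems take from the literature. Section \ref{sec3} presents the construction with words, and Section \ref{sec4} uses it to prove Theorems \ref{thmC} and \ref{thmB}. Section \ref{sec5} treats the conjugacy invariants of linear operators. Section \ref{sec6} completes the proof of Theorem \ref{thmA}.

\section{Topological preliminaries}\label{sec2}

Throughout, $G$ is a finite group, and representations are real, finite-dimensional and orthogonal. In a Euclidean space, $B_r(x)$ is the open ball with radius $r$ and centre $x$, and $B_r=B_r(0)$. Manifolds are second countable, Hausdorff and without boundary, and ${\rm dist}$ refers to any metric that induces the topology. A map is {\bf LIP} at a point if it is {\em bi\/}-Lipschitz on some neighbourhood of that point. It is LIP on a set if it is LIP at each point of the set. A Lipschitz manifold is a manifold with an atlas whose transition maps are LIP.

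Let $G$ act on a manifold $P$, and denote by $G_p$ the isotropy group of $p\in P$. A {\bf linear chart} at $p$ is a $G_p$-equivariant homeomorphism from a $G_p$-invariant open neighbourhood $W$ of $p$ onto a ball $B_r$ in a representation of $G_p$, such that $p\mapsto0$ and $gW\cap W=\varnothing$ for all $g\notin G_p$. If every point has a linear chart, then $P$ is a {\bf locally linear $G$-manifold}. A {\bf Lipschitz $G$-manifold} is a Lipschitz manifold on which $G$ acts by LIP maps in such a way that every point has a LIP linear chart. Smooth $G$-manifolds are examples.

An equivariant one-to-one map preserves isotropy groups. Hence an equivariant open embedding $h:P\to Q$ restricts to an open embedding $P^H\to Q^H$ for every $H\le G$. For Lipschitz $G$-manifolds $P$, $Q$, call such an $h$ {\bf admissible} if each of these restrictions is LIP on every four-dimensional component of $P^H$.

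\begin{prop}[{\cite{Su}, \cite[Sec.\ 4]{TV}}]\label{prop21}
If $n\ne4$, then every homeomorphism between open subsets of $\R^n$ is a uniform limit of LIP homeomorphisms between the same sets.
\end{prop}

\begin{prop}[\cite{CSSW}]\label{prop22}
Equivariantly homeomorphic representations of $G$ of dimension at most five are linearly isomorphic.
\end{prop}

By character theory, Proposition \ref{prop22} is equivalent to its special case for cyclic groups. It is needed only for Theorem \ref{thmB} and its consequences.

Invariance of domain will be used without further comment, and so will the following consequence of the contraction principle. If a smooth map $\psi$ on a ball $D$ satisfies $|D\psi-rI|\le r/2$ for some $r>0$, then
\begin{equation}\label{eq21}
\tfrac r2|x-y|\le|\psi(x)-\psi(y)|\le\tfrac{3r}2|x-y|\,,\qquad
\psi\bigl(B_\rho(x)\bigr)\supset B_{r\rho/2}\bigl(\psi(x)\bigr)
\end{equation}
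for all $x,y\in D$ and all $\rho>0$ with $B_\rho(x)\subset D$.

\section{Telescoping words}\label{sec3}

Conjugating a map $f$ by a homothety of ratio $r$ divides its displacement by $r$ and leaves its Lipschitz constant unchanged. The aim of this section is to glue such conjugates together, with $r\to\infty$ near a given closed set. The homotheties themselves cannot be glued, since the gradient of a cut-off function would destroy invertibility. The remedy is to replace one steep interpolation by an alternating product of many gentle ones.

Let $E$ be a representation of $G$, and let $Z\subset E$ be a non-empty closed invariant set. Given $\eta>0$, put
$$
q=\#G\,,\qquad \kappa=\frac{\eta}{2q+2}\,,\qquad \delta={\rm dist}(\cdot,Z)\,,
$$
and for $b\in E\setminus Z$ put
$$
D_b=B_{\delta(b)/50}(b)\,,\qquad r(b)=\max\{1,\kappa/\delta(b)\}\,.
$$
For an open ball $D\subset E$, let $\cF(D)$ be the free group with one generator $[\psi]$ for each smooth map $\psi:D\to E$. These maps are referred to as {\bf letters}. Note that $[\psi]^{-1}$ is a formal inverse, unrelated to the map $\psi^{-1}$. Restricting all letters to a smaller ball defines a homomorphism of free groups. A word is {\bf alternating} if it has the form $[\psi_1][\psi_2]^{-1}[\psi_3]\cdots[\psi_{2j}]^{-1}[\psi_{2j+1}]$.

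\begin{lem}\label{lem31}
There is an $\ell\in\N$, depending only on $\dim E$ and $q$, and for each $b\in E\setminus Z$ an alternating word $w_b$ of length at most $\ell$ in letters on $D_b$, such that:
\begin{enumerate}
\item $w_b$, $w_{b'}$ restrict to the same element of $\cF(D)$ for every open ball $D\subset D_b\cap D_{b'}$;
\item for $g\in G$, the word $w_{gb}$ arises from $w_b$ by replacing each letter $\psi$ with $g\psi g^{-1}$;
\item each letter $\psi$ of $w_b$ satisfies $|\psi-\id|\le\eta/2$ and $|D\psi-r(b)I|\le r(b)/2$ on $D_b$;
\item if $\delta(b)\ge\eta$, then each letter of $w_b$ is the identity map;
\item if $Z$ is a half-space, then each letter $\psi$ of $w_b$ satisfies $r(b)/2\le(\delta\circ\psi)/\delta\le3r(b)/2$ on $D_b$.
\end{enumerate}
\end{lem}

\begin{proof}
The argument has three steps. The constants $C$, $C'$, $k$, $m$ below depend only on $\dim E$ and $q$.

\step{I}{A Whitney cover.}
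Choose a maximal family of points $p_1,p_2,\ldots$ in $E\setminus Z$ for which the balls $B_{\delta_i/100}(p_i)$ are disjoint, where $\delta_i=\delta(p_i)$. For every $b\notin Z$ there is an $i$ with $|b-p_i|<(\delta(b)+\delta_i)/100$. Since $\delta$ is $1$-Lipschitz, this implies $|b-p_i|<2\delta_i/99$ and $D_b\subset B_{\delta_i/20}(p_i)$. Pick smooth invariant functions $\lambda_i:E\to[0,1]$ with
$$
\lambda_i=1\ \text{ on }\ GB_{\delta_i/20}(p_i)\,,\qquad
\lambda_i=0\ \text{ off }\ GB_{\delta_i/10}(p_i)\,,\qquad
|\nabla\lambda_i|\le C/\delta_i\,.
$$
On each $D_b$, then, at least one $\lambda_i$ is identically $1$.

Let $I(b)$ be the set of all $i$ for which $\lambda_i$ does not vanish identically on $D_b$. If $i\in I(b)$, then $|b-gp_i|<\delta(b)/50+\delta_i/10$ for some $g\in G$, and hence
\begin{equation}\label{eq31}
\tfrac56<\delta_i/\delta(b)<\tfrac65\,,\qquad D_b\subset\Omega_i:=GB_{\delta_i/2}(p_i)\,.
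\end{equation}
The disjoint balls $B_{\delta_i/100}(p_i)$ with $i\in I(b)$ all lie in $GB_{\delta(b)}(b)$. Comparing volumes gives a bound $\#I(b)\le k$.

\step{II}{The letters.}
Pick $z_i\in Z$ with $|z_i-p_i|=\delta_i$. For each component $W$ of $\Omega_i$, let $z_W$ be the mean of the points $gz_i$ over all $g\in G$ with $gp_i\in W$. Then $z_{gW}=gz_W$. As $W$ has diameter at most $q\delta_i$, also $|x-z_W|\le(q+1)\delta_i$ for all $x\in W$. Thus
$$
\varphi_i(x)=z_W+r(p_i)(x-z_W)\qquad\forall x\in W
$$
defines an equivariant map $\varphi_i:\Omega_i\to E$ with $|\varphi_i-\id|\le(q+1)\kappa=\eta/2$.

Let $D\subset D_b$ be an open ball. Consider families $s=(s_i)$ of smooth functions $D\to[0,1]$ such that $s_i\equiv0$ for all $i\notin I(b)$ and $s_i\equiv1$ for at least one $i$. For each such family define the letter
$$
\psi_s=\sum\nolimits_i a_i\varphi_i\,,\qquad\text{where}\quad a_i=s_i\Big/\sum\nolimits_j s_j\,,
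$$
and where terms with $s_i\equiv0$ are omitted. This makes sense by (\ref{eq31}). Clearly $|\psi_s-\id|\le\eta/2$, and
\begin{equation}\label{eq32}
D\psi_s=\Bigl(\sum\nolimits_i a_i\,r(p_i)\Bigr)I+\sum\nolimits_i(\varphi_i-\id)\otimes\nabla a_i\,.
\end{equation}
By (\ref{eq31}), the coefficient of $I$ differs from $r(b)$ by at most $r(b)/5$. Suppose that, for some $m\in\N$,
\begin{equation}\label{eq33}
|\nabla s_i|\le C/(m\delta_i)\qquad\forall i\,.
\end{equation}
Since $\sum_js_j\ge1$, the last sum in (\ref{eq32}) then has norm at most $C'\kappa/(m\delta(b))\le C'r(b)/m$, with $C'$ independent of $m$. Fix $m\ge4C'$. Then every $\psi_s$ satisfying (\ref{eq33}) obeys the bounds in (iii).

If $\delta(b)\ge\eta$, then $r(p_i)=1$ for all $i\in I(b)$, so $\psi_s=\id$. If $Z$ is a half-space, then $\delta$ is affine off $Z$ and every $z_W$ lies in $\partial Z$, so $\delta\circ\psi_s=\bigl(\sum_ia_i\,r(p_i)\bigr)\delta$. Hence these letters also comply with (iv) and (v).

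\step{III}{The words.}
Define maps $\sigma_1,\ldots,\sigma_{2m-1}:[0,1]\to[0,1]$ by
$$
\sigma_{2\nu+1}(t)=(\nu+t)/m\,,\qquad \sigma_{2\nu}(t)=\nu/m\,.
$$
For every family $(y_t)_{0\le t\le1}$ in a group, the product
\begin{equation}\label{eq34}
\prod_{\nu=1}^{2m-1}y_{\sigma_\nu(t)}^{(-1)^{\nu+1}}
=y_{t/m}\;y_{1/m}^{-1}\;y_{(1+t)/m}\;y_{2/m}^{-1}\cdots y_{(m-1)/m}^{-1}\;y_{(m-1+t)/m}
\end{equation}
telescopes to $y_0$ if $t=0$, and to $y_1$ if $t=1$.

Let $J\subset I(b)$, and let $s$ be a family as in Step II with $s_i\equiv1$ for some $i\notin J$. Define words $w_J(s)$ recursively by $w_\varnothing(s)=[\psi_s]$ and
$$
w_J(s)=\prod_{\nu=1}^{2m-1}w_{J\setminus\{j\}}\bigl(s^{j,\nu}\bigr)^{(-1)^{\nu+1}}\,,\qquad j=\max J\,,
$$
where $s^{j,\nu}$ is $s$ with $s_j$ replaced by $\sigma_\nu\circ s_j$. The word $w_J(s)$ is alternating and has length $(2m-1)^{\#J}$. Moreover,
\begin{equation}\label{eq35}
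w_J(s)=w_{J\setminus\{i\}}(s)\ \text{ in }\cF(D)\qquad\text{if $i\in J$ and either $s_i\equiv0$ or $s_i\equiv1$}\,.
\end{equation}
For $i=\max J$ this is the telescoping of (\ref{eq34}). For $i<\max J$ it follows by induction on $\#J$, applied to each factor.

Now let $\lambda=(\lambda_i)$, and let $J(D)$ be the set of all $i$ for which $\lambda_i|_D$ is neither identically $0$ nor identically $1$. Put
$$
w_b=w_{J(D_b)}(\lambda|_{D_b})\,,\qquad \ell=(2m-1)^k\,.
$$
In each letter $\psi_s$ of $w_b$, every $s_i$ is either constant or of the form $\sigma_\nu\circ\lambda_i$. So (\ref{eq33}) holds, and Step II gives (iii), (iv) and (v). By (\ref{eq35}), the restriction of $w_b$ to a ball $D\subset D_b$ equals $w_{J(D)}(\lambda|_D)$ in $\cF(D)$. The latter does not depend on $b$, which proves (i). Finally, (ii) holds because each $\lambda_i$ is invariant and each $\varphi_i$ is equivariant.
\end{proof}

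These words will now be turned into maps. Let $M$, $N$ be compact metric $G$-spaces. A point $(\omega,b)$ of $M\times E$ or $N\times E$ is said to lie {\bf over} its {\bf base point} $b$. Given an open invariant set $O\subset E$, an {\bf $\varepsilon$-pair over} $O$ consists of two continuous, equivariant, one-to-one maps
$$
f^+:M\times O\to N\times E\,,\qquad f^-:N\times O\to M\times E
$$
that move base points by less than $\varepsilon$, and for which $f^-\circ f^+$ and $f^+\circ f^-$ equal the identity wherever they are defined. Nothing is assumed about the motion in $M$ or $N$.

For a letter $\psi$ write $\widehat\psi=\id\times\psi$. For $b\notin Z$ let
$$
S(b)=\begin{cases}
\overline{B_\eta(b)}\cap\{\delta\ge\kappa/4\}&\text{if $Z$ is a half-space}\,,\\
\overline{B_\eta(b)}&\text{otherwise}\,.
\end{cases}
$$

\begin{theorem}\label{thm32}
Let $f^\pm$ be an $\varepsilon$-pair over $O$ with $\varepsilon\le\kappa/(1000\ell)$. Let $O'\subset E\setminus Z$ be open and invariant, with $S(b)\subset O$ for all $b\in O'$. Then there are continuous, equivariant, one-to-one maps
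$$
F^+:M\times O'\to N\times(E\setminus Z)\,,\qquad F^-:N\times O'\to M\times(E\setminus Z)\,,
$$
whose two compositions equal the identity wherever they are defined, such that for every $b\in O'$:
\begin{enumerate}
\item over $b$, the maps $F^\pm$ move base points by less than $\min\{2\ell\varepsilon,\delta(b)/500\}$;
\item if $\delta(b)\ge\eta$, then $F^\pm=f^\pm$ over $b$;
\item over a neighbourhood of $b$, each of $F^\pm$ is a composition of at most $\ell$ maps $\widehat\psi^{-1}f^+\widehat\psi$ and $\widehat\psi^{-1}f^-\widehat\psi$, where the $\psi$ are letters of $w_b$. When this composition is applied to a point over $b$, the maps $f^\pm$ are evaluated only over $S(b)$.
\end{enumerate}
\end{theorem}

\begin{proof}
To {\em evaluate\/} $w_b$ or $w_b^{-1}$ means to replace each symbol $[\psi]^{\pm1}$ by $\widehat\psi^{-1}f^\pm\widehat\psi$ and to compose the resulting maps. Since $w_b$ is alternating, the factors $M$, $N$ match up. Put
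$$
\rho_b=2\ell\varepsilon/r(b)\le\min\{2\ell\varepsilon,\delta(b)/500\}\,.
$$

Let $b,b'\in O'$ with $|b'-b|\le\delta(b)/200$. Let $\psi$ be a letter of $w_b$, and let $|x-b'|<\rho_b$. Then $|\psi(x)-b'|<\eta/2+\kappa/500<\eta$. If $Z$ is a half-space, then also $\delta(\psi(x))\ge r(b)\delta(x)/2\ge\kappa/4$. Hence $\psi(x)\in S(b')\subset O$. Furthermore $B_{2\varepsilon/r(b)}(x)\subset D_b$. By (\ref{eq21}), therefore, $\widehat\psi^{-1}f^\pm\widehat\psi$ is defined over $x$ and moves base points by less than $2\varepsilon/r(b)$. By induction along the word, $w_b^{\pm1}$ can be evaluated at every point over $b'$, and all intermediate points lie over $B_{\rho_b}(b')$.

Define $F^\pm$ over $b$ by evaluating $w_b^{\pm1}$. The crucial observation is that
\begin{equation}\label{eq36}
\text{evaluating $w_b^{\pm1}$ yields $F^\pm$ over every $b'\in O'$ with $|b'-b|\le\delta(b)/200$}\,.
\end{equation}
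To see this, note that $D=B_{\delta(b)/100}(b')$ is contained in $D_b\cap D_{b'}$. When $w_b^{\pm1}$ or $w_{b'}^{\pm1}$ is evaluated over $b'$, all intermediate points lie over $D$, so only the restrictions of the letters to $D$ matter. By Lemma \ref{lem31}(i), both restricted words reduce to one and the same word by deletion of adjacent pairs $[\psi]^{\pm1}[\psi]^{\mp1}$. No such deletion changes the value, because $f^\pm\circ f^\mp$ is the identity wherever it is defined. This proves (\ref{eq36}).

Continuity, (i) and (iii) are now clear. Equivariance follows from Lemma \ref{lem31}(ii), and assertion (ii) follows from Lemma \ref{lem31}(iv). If $F^\pm$ maps a point over $b$ to a point over $O'$, then by (i) and (\ref{eq36}) the value of $F^\mp$ at the image is found by evaluating $w_b^{\mp1}$, and so it equals the original point. Finally, suppose that two points over $b$ and $b'$ have the same image, where $\delta(b')\le\delta(b)$. Then $|b-b'|<\delta(b)/250$. By (\ref{eq36}) both images are computed by the same composition of one-to-one maps, so the two points coincide.
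\end{proof}

\begin{rem}
Composing displaced copies of a map and its inverse is an idea familiar from the wrapping, or furling, arguments of geometric topology; see \cite{EK,Sie}. Control in proportion to $\delta$ plays the role that bounded hyperbolic distance plays in \cite{Su,TV}. What matters in Theorem \ref{thm32} is that the length $\ell$ depends neither on the scale $\delta(b)$ nor on $f^\pm$.
\end{rem}

\section{Equivariant Lipschitz approximation}\label{sec4}

Theorem \ref{thm32} is applied twice in this section. The first application extends embeddings that are close to the identity. For trivial $G$ it is a form of the deformation theorems of Edwards and Kirby \cite{EK} and of Sullivan \cite{Su}.

\begin{lem}\label{lem41}
Given a representation $V$ of $G$ and $0<\eta<\frac12$, there is an $\varepsilon\in(0,\eta)$ with the following property. For every equivariant open embedding $\theta:B_4\to V$ with $|\theta-\id|<\varepsilon$, there is an equivariant homeomorphism $\Theta$ of $V$ such that:
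\begin{enumerate}
\item $\Theta=\theta$ on $B_{3/2}$, $\Theta=\id$ off $B_2$, and $|\Theta-\id|<\eta$;
\item if $H\le G$, $x\in V^H\cap\overline{B_2}$, and $\theta|_{V^H}$ is LIP on $V^H\cap B_{3\eta}(x)$, then $\Theta|_{V^H}$ is LIP at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that $V\ne\{0\}$. Take $E=V$, $Z=V\setminus B_2$ and $\varepsilon=\kappa/(1000\ell)$, and let $M$, $N$ be single points. Brouwer's fixed point theorem gives $\theta(B_4)\supset B_3$, so $\theta$, $\theta^{-1}$ form an $\varepsilon$-pair over $O=B_3$. Theorem \ref{thm32} with $O'=B_2$ yields mutually inverse homeomorphisms $F^\pm$ of $B_2$. They move each $b$ by less than $\delta(b)$, so they extend by the identity to homeomorphisms $\Theta^{\pm1}$ of $V$. Assertion (i) is immediate.

In the situation of (ii), there is an $L\ge1$ such that $\theta^{\pm1}|_{V^H}$ are $L$-Lipschitz near each point of the compact set $V^H\cap\overline{B_{2\eta}(x)}$. Let $Y=V^H\cap B_\eta(x)$ and $b\in Y\setminus Z$. By Lemma \ref{lem31}(ii) the letters of $w_b$ commute with $H$, so they and their inverses preserve $V^H$. By (\ref{eq21}) and Theorem \ref{thm32}(iii), the maps $\Theta^{\pm1}|_{V^H}$ are $(3L)^\ell$-Lipschitz near $b$.

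Now take $y,y'\in Y$. If the segment $[y,y']$ misses $Z$, then $|\Theta^{\pm1}(y)-\Theta^{\pm1}(y')|\le(3L)^\ell|y-y'|$. If it meets $Z$, then
$$
|\Theta^{\pm1}(y)-\Theta^{\pm1}(y')|\le|y-y'|+\delta(y)+\delta(y')\le2|y-y'|\,.
$$
Thus $\Theta^{\pm1}$ are Lipschitz on $Y$, which is a neighbourhood in $V^H$ of both $x$ and $\Theta(x)$.
\end{proof}

The second application removes a singularity along the fixed set. It uses the given map only on a compact set away from the singularity, and it reproduces this piece on all smaller scales. The representations $U$, $U'$ below need not be isomorphic.

\begin{lem}\label{lem42}
Let $U,U'\ne\{0\}$ be representations of $G$ without non-zero fixed vectors, and let $G$ act trivially on $\R^n=\R^n\times\{0\}$. Let $\Omega\subset\R^n\times U$ be open and invariant. Let $h:\Omega\to\R^n\times U'$ be an equivariant open embedding that is the identity on $\Omega\cap\R^n$ and LIP on $\Omega\setminus\R^n$. Then, for every open set $W\subset\R^n$ with compact closure in $\Omega\cap\R^n$, the restriction of $h$ to $\Omega_W=\Omega\cap(W\times U)$ is a uniform limit of equivariant LIP open embeddings.
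\end{lem}

\begin{proof}
Denote by $W_a$ the open $a$-neighbourhood of $W$ in $\R^n$, and choose $0<\eta<\frac12$ with $\overline{W_{3\eta}}\subset\Omega$. Let $E=\R^n\times\R$, with trivial action and coordinates $(x,t)$. Put
$$
Z=\{t\le0\}\,,\qquad O=W_{2\eta}\times(0,3)\,,\qquad O'=W\times(0,2)\,.
$$
For every $b\in O'$, the set $S(b)$ lies in the compact subset $K=\overline{W_\eta}\times[\kappa/4,5/2]$ of $O$. Let $M$, $N$ be the unit spheres of $U$, $U'$. Fix any $0<\varepsilon\le\kappa/(1000\ell)$ and an integer $\mu\ge3/\varepsilon$.

\step{I}{A radial coordinate that turns $h^{\pm1}$ into an $\varepsilon$-pair.}
The {\em $\rho$-tube\/} in $\R^n\times U$ or $\R^n\times U'$ is the set of all $(x,u)$ with $x\in\overline{W_{3\eta}}$ and $|u|\le\rho$. Both $h$ and $h^{-1}$ are continuous near the compact $0$-tube, and they fix it pointwise. Hence one can choose successively
$$
\varepsilon>\rho_{4\mu}>\rho_{4\mu-1}>\ldots>\rho_1>\rho_0=0
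$$
with two properties. First, $h^{\pm1}$ are defined on the $\rho_{4\mu}$-tube and change $x$ by less than $1/\mu$ there. Second, $h^{\pm1}$ map the $\rho_j$-tube into $\{|u|<\rho_{j+1}\}$ for every $j<4\mu$.

Let $\tau:[0,\rho_{4\mu}]\to[0,4]$ be the piecewise linear interpolation of $\tau(\rho_j)=j/\mu$. Wherever $0<|u|<\rho_{4\mu}$, use the coordinates
$$
(\omega,x,t)=\bigl(u/|u|,\,x,\,\tau(|u|)\bigr)
$$
in $M\times E$ or $N\times E$. Suppose that $h$ or $h^{-1}$ maps a point over $(x,t)\in O$ to a point over $(x',t')$. Then $|x'-x|<1/\mu$ and $0<t'<t+2/\mu$. In particular $x'\in W_{3\eta}$ and $t'<4-1/\mu$. Applying the second property to the inverse map therefore gives $t<t'+2/\mu$. So $h$, $h^{-1}$ form an $\varepsilon$-pair over $O$.

\step{II}{The new embedding.}
Let $F^\pm$ be given by Theorem \ref{thm32}. Define $h':\Omega_W\to\R^n\times U'$ to equal $F^+$ over $O'$, and to equal $h$ elsewhere. Since $F^+=h$ for $\eta\le t<2$, and since $F^+$ moves base points by less than $t/500$, the map $h'$ is continuous. It is clearly equivariant.

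To see that $h'$ is one-to-one, suppose that $F^+(y)=h(y')$, where $y$ lies over $O'$ and $y'\in\Omega_W$ does not. The point $F^+(y)$ lies over $O$, so $y'=h^{-1}(F^+(y))$ has a positive $t$-coordinate, which differs from that of $y$ by less than $(2\ell+1)\varepsilon<1$. As $y'$ does not lie over $O'$, its $t$-coordinate is at least $2$. Hence that of $y$ exceeds $\eta$. But then $h(y)=F^+(y)=h(y')$, a contradiction.

Thus $h'$ is an open embedding. Over $O'$, both $h$ and $h'$ change $x$ by less than $2\ell\varepsilon$ and take values in $\{|u|<\varepsilon\}$. Consequently $|h'-h|\le(4\ell+2)\varepsilon$, and $\varepsilon$ may be arbitrarily small.

\step{III}{The Lipschitz estimate.}
Since $\tau$ is bi-Lipschitz and $\tau(0)=0$, the Riemannian metric
$$
|dx|^2+dt^2+t^2|d\omega|^2
$$
lies between two constant multiples of the Euclidean one on $\{0<t<4\}$. With respect to this metric, and for every letter $\psi$ of $w_b$, the map $\widehat\psi$ stretches each tangent vector by a factor between $r(b)/2$ and $3r(b)/2$. This follows from Lemma \ref{lem31}(iii) for the $(x,t)$-directions, and from Lemma \ref{lem31}(v) for the $\omega$-directions. By compactness, there is an $L\ge1$ such that $h^{\pm1}$ are $L$-Lipschitz near each point over $K$. By Theorem \ref{thm32}(iii), the maps $F^\pm$ are $(3L)^\ell$-Lipschitz near each point over $O'$.

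In the Euclidean metric, therefore, $F^\pm$ are locally Lipschitz with one fixed constant. They extend continuously to $W\times\{0\}$ by the identity. A line segment either lies in $\R^n$ or meets $\R^n$ at most once. So both extensions are Lipschitz on a small ball about any point of $W\times\{0\}$, and they are mutually inverse near that point. Hence $h'$ is LIP on $W\times\{0\}$. Near every other point it is a composition of LIP maps.
\end{proof}

Call the group $G$ {\bf good} if, for all representations $V$, $V'$ of $G$, every admissible equivariant open embedding of $B_5\subset V$ into $V'$ is, on $B_4$, a uniform limit of equivariant LIP open embeddings $B_4\to V'$. It will turn out that every finite group is good. The next lemma passes from this local property to global approximation.

\begin{lem}\label{lem43}
The assertion of Theorem \ref{thmC}(i) holds whenever all isotropy groups of $P$ are good.
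\end{lem}

\begin{proof}
Linear charts can be shrunk and rescaled. Using an exhaustion of $P$ by compact invariant sets, choose a finite or infinite sequence of LIP linear charts at points $p_j$, each with image $B_6$, as follows. Write $B_a^j$ for the part of the $j$-th chart that corresponds to $B_a$. Then the sets $GB_1^j$ are to cover $P$, the sets $GB_6^j$ are to form a locally finite family, and $h(B_6^j)$ is to lie in a LIP linear chart $Q_j$ at $h(p_j)$. Decrease $\varepsilon$ so that every continuous map $\varepsilon$-close to $h$ is proper, sends each $B_5^j$ into $Q_j$, and sends each component of $P$ into the $h$-image of that component.

Let $C_j=\bigcup_{i\le j}G\overline{B_1^i}$ and $h_0=h$. Admissible equivariant homeomorphisms $h_j:P\to Q$ will be constructed so that $h_j$ is LIP on $C_j$, agrees with $h_{j-1}$ off $GB_2^j$, and is $2^{-j-1}\varepsilon$-close to $h_{j-1}$.

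Given $h_{j-1}$, work in the $j$-th pair of charts, with the group $G_{p_j}$. For every sufficiently small $\eta>0$, the map $h_{j-1}$ is LIP on the $4\eta$-neighbourhood of the compact set $C=C_{j-1}\cap\overline{B_2}$. As $G_{p_j}$ is good, there is an equivariant LIP open embedding $f$ of $B_4$ so close to $h_{j-1}$ that $\theta=h_{j-1}^{-1}\circ f$ is defined and satisfies the hypothesis of Lemma \ref{lem41}. The map $\theta$ is LIP on the $3\eta$-neighbourhood of $C$. Its restriction to any four-dimensional fixed subspace is LIP as well, because $h_{j-1}$ is admissible.

Let $\Theta$ be given by Lemma \ref{lem41}. Extend it to $GB_6^j$ by equivariance and to $P$ by the identity, and put $h_j=h_{j-1}\circ\Theta$. By Lemma \ref{lem41}(ii), $\Theta$ is admissible, and it is LIP on $C$ (take $H$ trivial). Since $|\Theta-\id|<\eta$, the map $h_j$ is admissible and LIP on $C_{j-1}$. It equals $f$ on $B_{3/2}$, so it is LIP on $C_j$. For small $\eta$ it is as close to $h_{j-1}$ as required.

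By local finiteness, $(h_j)$ is eventually constant on each compact set. Its limit $h'$ is therefore an equivariant LIP open embedding that is $\varepsilon$-close to $h$. Being proper, $h'$ has closed image. This image is also open and meets every component of $Q$, so it equals $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The two assertions are proved in turn.

\step{I}{Proof of (i).}
By Lemma \ref{lem43} it suffices to show that every finite group $G$ is good. By induction, assume that all proper subgroups of $G$ are good. Let $h:B_5\to V'$ be an admissible equivariant open embedding, where $B_5\subset V$. The spaces $V^G$, $V'^G$ have the same dimension $n$. Write $V=\R^n\times U$ and $V'=\R^n\times U'$, with $U$, $U'$ the orthogonal complements of the fixed spaces. Let $h_0$ be the restriction of $h$ to $B_5\cap\R^n$. Then
$$
h=h_1\circ(h_0\times\id_U)\,,
$$
where $h_1$ is an equivariant open embedding of $\Omega=(h_0\times\id_U)(B_5)$ that is the identity on $\Omega\cap\R^n$.

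If $V$ has a four-dimensional fixed subspace, then this subspace contains $\R^n$. In this case $h_0$ is LIP, and hence $h_1$ is admissible. Otherwise $h_1$ is admissible for trivial reasons, and Proposition \ref{prop21} applies to $h_0$ because $n\ne4$. In either case, $h_0$ is a uniform limit of LIP open embeddings $f_0$. If $U=\{0\}$, this finishes the argument.

Suppose that $U\ne\{0\}$. All isotropy groups of $\Omega\setminus\R^n$ are proper subgroups of $G$. By Lemma \ref{lem43}, for every $\gamma>0$ there is an equivariant LIP homeomorphism of $\Omega\setminus\R^n$ onto $h_1(\Omega\setminus\R^n)$ that differs from $h_1$ at $(x,u)$ by less than $\gamma|u|$. Extended by the identity on $\Omega\cap\R^n$, it is continuous and one-to-one, so it satisfies the hypotheses of Lemma \ref{lem42}. With $W=h_0(B_{9/2}\cap\R^n)$, it follows that $h_1|_{\Omega_W}$ is a uniform limit of equivariant LIP open embeddings $f_1$.

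For $f_0$ close to $h_0$, the set $(f_0\times\id_U)(B_4)$ lies in a fixed compact subset of $\Omega_W$, on which $h_1$ is uniformly continuous. Hence the equivariant LIP open embeddings $f_1\circ(f_0\times\id_U)$ approximate $h$ uniformly on $B_4$. Thus $G$ is good.

\step{II}{Proof of (ii).}
Uniqueness is assertion (i), applied to the identity map. For existence, cover $P$ by countably many sets $P_j$, each of which is the union of the translates of one linear chart. The chart makes $P_j$ a Lipschitz $G$-manifold.

Suppose that $P'=P_1\cup\ldots\cup P_{j-1}$ has been given the structure of a Lipschitz $G$-manifold. Then $Y=P'\cap P_j$ carries two such structures. By (i), there is an equivariant homeomorphism $\chi$ of $Y$ that is LIP from the structure of $P_j$ to that of $P'$, and that moves each $p$ by less than ${\rm dist}(p,P\setminus Y)$. Extended by the identity, $\chi$ is a continuous bijection of $P_j$ and hence a homeomorphism. Transport the structure of $P_j$ by $\chi$. The result agrees on $Y$ with the structure of $P'$, so the latter extends to $P'\cup P_j$. Induction on $j$ completes the proof.
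\end{proof}

\begin{rem}\label{rem44}
By the work of Donaldson and Sullivan \cite{DS}, some topological $4$-manifolds have no Lipschitz structure, and some pairs of homeomorphic smooth $4$-manifolds admit no LIP homeomorphism. Multiply these examples by a representation without non-zero fixed vectors. The $4$-manifolds reappear as fixed sets, so for every $G$ both parts of Theorem \ref{thmC} fail without their conditions on dimension four.
\end{rem}

For representations, an invariant four-dimensional fixed subspace can be dealt with by changing the homeomorphism before approximating it.

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $h:V\to V'$ be an equivariant homeomorphism, and let $Y_1,\ldots,Y_k$ be the four-dimensional subspaces of the form $V^H$. Each $Y_j$ is invariant, so $Y_j=V^{H_j}$, where the normal subgroup $H_j$ is the kernel of the action on $Y_j$. Then $h(Y_j)=V'^{H_j}=:Y_j'$. By Proposition \ref{prop22}, the representations $Y_j$, $Y_j'$ are isomorphic. In other words, each irreducible representation that is trivial on some $H_j$ has the same multiplicity in $V$ and in $V'$. So there is an equivariant linear isomorphism $T:\sum_jY_j\to\sum_jY_j'$, and necessarily $TY_j=Y_j'$ for all $j$.

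Suppose that $h=T$ on $Y_i$ for all $i<j$. Then $f=h^{-1}\circ T|_{Y_j}$ is an equivariant homeomorphism of $Y_j$ that fixes $Y_i\cap Y_j$ pointwise for all $i<j$. The splitting $V=Y_j\oplus Y_j^\perp$ is invariant, so
$$
Y_i=(Y_i\cap Y_j)\oplus(Y_i\cap Y_j^\perp)\,.
$$
Hence $f\times\id_{Y_j^\perp}$ fixes $Y_i$ pointwise for all $i<j$, and $h\circ(f\times\id_{Y_j^\perp})$ equals $T$ on $Y_i$ for all $i\le j$. After $k$ such replacements, $h$ is admissible.

Theorem \ref{thmC}(i) now yields an equivariant LIP homeomorphism $h':V\to V'$. Subtracting the fixed vector $h'(0)$, assume that $h'(0)=0$. If $h'$ is $L$-bi-Lipschitz on $B_\rho$, then $x\mapsto jh'(x/j)$ is equivariant and $L$-bi-Lipschitz on $B_{j\rho}$ for every $j\in\N$. By the Arzel\`a--Ascoli theorem, a subsequence converges to an equivariant $L$-bi-Lipschitz map $V\to V'$. Its image is open and closed, so the map is onto.
\end{proof}

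\section{Linear operators and their invariants}\label{sec5}

Let $A$ be a linear operator on $X$, and let $X^A_{[r]}$ be the spectral subspace on which it acts as $A_{[r]}$. For $r>0$, the Jordan decomposition reads
$$
A_{[r]}=rS_Ae^{N_A}\,,
$$
where $S_A$, $N_A$ commute, $N_A$ is nilpotent, and $S_A$ is orthogonal for a suitable inner product. The value of $r$ will always be clear from the context. Put
$$
K_i^A=\ker N_A\cap{\rm range}\,N_A^i\subset X^A_{[r]}\qquad\forall i\ge0\,.
$$
The operator induced by $A$ on $K_i^A/K_{i+1}^A$ is diagonalizable over $\C$. The multiplicity of its eigenvalue $z$ is the number of complex Jordan blocks of $A_{[r]}$ with eigenvalue $z$ and size $i+1$. This gives the following criterion.

\begin{prop}\label{prop51}
Let $r>0$. Suppose that some linear isomorphism $T:K_1^A\to K_1^B$ satisfies $TA=BT$ and $TK_i^A=K_i^B$ for all $i\ge1$. Then $A_{[r]}$, $B_{[r]}$ have similar anti-diagonal parts.
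\end{prop}

The first lemma collects topological invariants. Its ideas go back to \cite{KR}. Some care is needed to split off $A_{\sf per}$, because non-diagonalizable blocks may have periodic points as well.

\begin{lem}\label{lem52}
Let $A\cj{0}B$. Then $A_{[0]}$, $B_{[0]}$ are similar, the anti-diagonal parts of $A_{[1]}$, $B_{[1]}$ are similar, $A_{\sf irr}$, $B_{\sf irr}$ are similar, and $A_{\sf per}\cj{0}B_{\sf per}$.
\end{lem}

\begin{proof}
Let $h$ satisfy (\ref{eq11}). Then $h(A^kX)=B^kX$, so $A^k$, $B^k$ have equal rank for every $k$. Hence $A_{[0]}$, $B_{[0]}$ are similar. Restricting $h$ to $A^dX$, assume from now on that $A$, $B$ are invertible. Take $r=1$ in the notation above.

\step{I}{A topological description of the spaces $K_i^A$.}
By compactness, there are integers $k_n\to\infty$ with $S_A^{k_n}\to I$ and $S_B^{k_n}\to I$. Let $\Gamma^A$ be the set of all maps $\gamma:\Z\to X$ for which there is a sequence $(x_n)$ in $X$ with $A^{jk_n}x_n\to\gamma(j)$ for every $j\in\Z$. Composition with $h$ maps $\Gamma^A$ onto $\Gamma^B$. It will be shown that
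\begin{equation}\label{eq51}
\Gamma^A=\Bigl\{j\mapsto\sum\nolimits_{i=0}^{d-1}j^iu_i\;:\;u_i\in K_i^A\Bigr\}\,,
\end{equation}
and of course the same then holds for $B$.

Let $\gamma\in\Gamma^A$. The sequences $A^{(j\pm1)k_n}x_n$ are bounded, so the contracting and the expanding components of $A^{jk_n}x_n$ tend to $0$. One may therefore assume that $x_n\in X^A_{[1]}$. Then
$$
\gamma(j)=\lim\nolimits_{n\to\infty}\sum\nolimits_{i=0}^{d-1}j^iu_{i,n}\,,\qquad\text{where}\quad u_{i,n}=k_n^iN_A^ix_n/i!\,.
$$
By polynomial interpolation, each $u_{i,n}$ converges to some $u_i\in{\rm range}\,N_A^i$. Since $N_Au_{i,n}=(i+1)u_{i+1,n}/k_n\to0$, in fact $u_i\in K_i^A$. Conversely, if $u=N_A^iv\in K_i^A$, then $x_n=i!\,v/k_n^i$ yields $\gamma(j)=j^iu$. As $\Gamma^A$ is a linear space, (\ref{eq51}) follows.

\step{II}{The anti-diagonal parts.}
Evaluating (\ref{eq51}) at $j=0$ shows that $h(K_0^A)=K_0^B$. For $p\in K_0^A$ and $u\in K_1^A$, the map $j\mapsto h(p+ju)$ lies in $\Gamma^B$. In particular $h(p+u)-h(p)\in K_1^B$. By symmetry, $h$ maps the cosets of $K_1^A$ in $K_0^A$ onto those of $K_1^B$ in $K_0^B$, and $h(K_1^A)=K_1^B$.

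Replacing $u$ by $u/m$ with $m\in\N$ shows that $t\mapsto h(p+tu)$ is a polynomial of degree less than $d$ on $\Q$, and by continuity on $\R$. Interpolation in each variable shows that $h|_{K_1^A}$ is a polynomial map. So is its inverse. Hence its derivative $T$ at $0$ is invertible, and $TA=BT$. For $u\in K_i^A$ with $i\ge1$, the coefficient of $j^i$ in $h(j^iu)$ is $Tu$, so $Tu\in K_i^B$ by (\ref{eq51}). By symmetry, $TK_i^A=K_i^B$, and Proposition \ref{prop51} applies.

\step{III}{The periodic and irrational parts.}
By Step II, $h$ induces a topological conjugacy between the operators $A'$, $B'$ induced on $K_0^A/K_1^A$, $K_0^B/K_1^B$. These are similar to $A_{\sf per}\oplus A_{\sf irr}$ and $B_{\sf per}\oplus B_{\sf irr}$. Restriction to the periodic points gives $A_{\sf per}\cj{0}B_{\sf per}$.

The closure $\mathcal G$ of the group generated by the pair $(A',B')$ is compact and abelian. It acts on both quotients, and the induced conjugacy is $\mathcal G$-equivariant. Thus the two fixed spaces of any closed subgroup of $\mathcal G$ have equal dimension. For a character $\chi$ of $\mathcal G$, let $\Delta(\chi)$ be the difference of its multiplicities in the two complexified quotients. Then $\Delta(1)=0$ and $\Delta(\chi^{-1})=\Delta(\chi)$. The characters that are trivial on $\ker\chi$ are the powers of $\chi$. Therefore
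$$
\sum\nolimits_{k\ge1}\Delta(\chi^k)=0\qquad\text{for every $\chi$ of infinite order}\,.
$$
If $\Delta(\chi)\ne0$ for such a $\chi$, then this identity fails for the highest power of $\chi$ at which $\Delta$ is non-zero. So $\Delta$ vanishes on all characters of infinite order. These correspond to the eigenvalues that are not roots of unity, and hence $A_{\sf irr}$, $B_{\sf irr}$ are similar.
\end{proof}

The second lemma provides the metric invariants. The use of Rademacher's theorem in its proof follows \cite{KS}.

\begin{lem}\label{lem53}
If $A\cj{1^-}B$, then $A$, $B$ are Lyapunov similar. If $A\cj{1}B$, then in addition $A_{[r]}$, $B_{[r]}$ have similar anti-diagonal parts for every $r>0$ with $r\ne1$.
\end{lem}

\begin{proof}
As before, assume that $A$, $B$ are invertible. Passing to the inverses if necessary, consider only $r<1$. A H\"older conjugacy $h$ maps
$$
L^A(r):=\bigoplus\nolimits_{s\le r}X^A_{[s]}=\bigl\{x\in X:\limsup\nolimits_{n\to\infty}|A^nx|^{1/n}\le r\bigr\}
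$$
into $\bigcap_{0<\beta<1}L^B(r^\beta)=L^B(r)$, and by symmetry onto this space. So $L^A(r)$, $L^B(r)$ have equal dimension, and $A$ preserves the orientation of the former precisely if $B$ preserves that of the latter. As $r$ is arbitrary, $A$, $B$ are Lyapunov similar.

Now let $h$ be a Lipschitz conjugacy. For $x,y\in L^A(r)$, the difference $x-y$ lies in $\bigoplus_{s<r}X^A_{[s]}$ precisely if $\limsup_{n}|A^nx-A^ny|^{1/n}<r$. This condition is preserved by $h$ and $h^{-1}$. Passing to quotients therefore gives a conjugacy $f:X^A_{[r]}\to X^B_{[r]}$. Here $f^{\pm1}$ is the restriction of $h^{\pm1}$ followed by a spectral projection. Thus $f^{\pm1}$ are Lipschitz near $0$, and by the conjugacy equation they are locally Lipschitz everywhere.

If $f$ is differentiable at $x$, then
$$
Df(A^nx)=S_B^n\,e^{nN_B}Df(x)\,e^{-nN_A}S_A^{-n}
$$
stays bounded as $n\to\infty$. So the polynomial $n\mapsto e^{nN_B}Df(x)e^{-nN_A}$ is constant. By Rademacher's theorem,
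\begin{equation}\label{eq52}
N_B\,Df=Df\,N_A
\end{equation}
almost everywhere. Every mollification $\widetilde f$ of $f$ satisfies (\ref{eq52}) everywhere. Hence $D\widetilde f$ maps $K_i^A$ into $K_i^B$ at every point, and by the symmetry of second derivatives,
$$
D^2\widetilde f(N_Av,u)=N_BD^2\widetilde f(v,u)=D^2\widetilde f(v,N_Au)=0\qquad\forall v\in X^A_{[r]},\ u\in\ker N_A\,.
$$
So $\widetilde f$ is affine on $K_1^A$, and its linear part maps $K_i^A$ into $K_i^B$ for all $i\ge1$. In the limit, $f|_{K_1^A}$ is linear and maps $K_i^A$ into $K_i^B$. The same holds for $f^{-1}$, and Proposition \ref{prop51} applies.
\end{proof}

The last lemma supplies conjugacies away from the unit circle. Its first part is a discrete version of the spiral maps in \cite{BW,KS}.

\begin{lem}\label{lem54}
Let $r>0$ with $r\ne1$, and let $S$, $S'$ be orthogonal operators on $\R^k$.
\begin{enumerate}
\item If $\det S=\det S'$, then $rS$, $rS'$ are conjugate by a globally bi-Lipschitz map.
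\item If $N$ is nilpotent and commutes with $S$, then $rSe^N\cj{1^-}rS$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), choose a Lipschitz path $R:[0,1]\to SO(k)$ from $I$ to $S'S^{-1}$. The rule $R(t+1)=S'R(t)S^{-1}$ extends it to a Lipschitz path on $\R$. Put $h(0)=0$ and $h(x)=R(\log|x|/\log r)\,x$ for $x\ne0$. Then $h(rSx)=rS'h(x)$. The map $h$ is Lipschitz because $|\nabla\log|x||=1/|x|$. Its inverse has the same form, with $R^{-1}$ in place of $R$.

For (ii), split $\R^k$ orthogonally along the flag $(\ker N^j)_j$, and multiply the norm on the $j$-th summand by $c^j$. This keeps $S$ orthogonal, and for large $c$ it makes $|N|<|\log r|$. With $\Phi_t=r^te^{tN}$, the derivative of $t\mapsto\log|\Phi_tx|$ is then bounded away from $0$, uniformly in $x\ne0$. So $(t,\omega)\mapsto\Phi_t\omega$ is a diffeomorphism of $\R\times\{|\omega|=1\}$ onto $\R^k\setminus\{0\}$. Put $h(0)=0$ and $h(\Phi_t\omega)=r^t\omega$. This homeomorphism conjugates $rSe^N=S\Phi_1$ to $rS$, and $Dh(\Phi_t\omega)=Dh(\omega)e^{-tN}$. Consequently, for every $0<\beta<1$,
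$$
|Dh(x)|+|D(h^{-1})(x)|\le C\bigl(1+\bigl|\log|x|\bigr|\bigr)^k\le C_\beta|x|^{\beta-1}\qquad\text{if }0<|x|<1\,.
$$
Integration along segments shows that $h$, $h^{-1}$ are $\beta$-H\"older near $0$.
\end{proof}

\section{Characterizing Lipschitz conjugacy}\label{sec6}

It remains to assemble the results of the two preceding sections.

\begin{proof}[Proof of Theorem \ref{thmA}]
The implication (ii)$\Rightarrow$(i) is trivial. Lemmas \ref{lem52} and \ref{lem53} give (i)$\Rightarrow$(iii), and Lemma \ref{lem52} gives (iii)$\Rightarrow$(iv).

\step{I}{Proof of (iv)$\Rightarrow$(ii).}
Up to similarity,
$$
A=A_{\sf AD}\oplus A_{\sf irr}\oplus A_{\sf per}\oplus\bigoplus\nolimits_{r\ne0,1}rS_r\oplus0\,,\qquad
B=B_{\sf AD}\oplus B_{\sf irr}\oplus B_{\sf per}\oplus\bigoplus\nolimits_{r\ne0,1}rS_r'\oplus0\,,
$$
with orthogonal operators $S_r$, $S_r'$. By (iv), the first two pairs of summands are linearly conjugate. The operators $A_{\sf per}$, $B_{\sf per}$ generate equivariantly homeomorphic representations of a finite cyclic group. By Theorem \ref{thmB}, they are conjugate by a globally bi-Lipschitz map, which can be taken to fix $0$.

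Since $A$, $B$ are Lyapunov similar and have similar anti-diagonal parts, $S_r$ and $S_r'$ have the same size and the same determinant. So Lemma \ref{lem54}(i) applies to $rS_r$, $rS_r'$. Counting dimensions shows that the two zero summands have equal size as well. The product of the conjugacies between corresponding summands proves (ii).

\step{II}{Characterizing H\"older conjugacy.}
If $A\cj{1^-}B$, then $A\cj{0}B$, and $A$, $B$ are Lyapunov similar by Lemma \ref{lem53}. Conversely, assume these two conditions. By Lemma \ref{lem52}, the operators $A_{[0]}$, $B_{[0]}$ are similar, and the pair $A_{[1]}$, $B_{[1]}$ satisfies (iv). So $A_{[1]}\cj{1}B_{[1]}$ by Step I. For every other $r$, Lemma \ref{lem54} and Lyapunov similarity give
$$
A_{[r]}\cj{1^-}rS_A\cj{1}rS_B\cj{1^-}B_{[r]}\,.
$$
Taking the product over all $r$ yields $A\cj{1^-}B$.
\end{proof}

The contrast with Proposition \ref{propBW} is sharpest for operators without contraction or expansion.

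\begin{cor}\label{cor61}
Let all eigenvalues of the operators $A$, $B$ on $\R^d$ have modulus $1$. Then $A\cj{0}B$ if and only if $A$, $B$ are conjugate by a globally bi-Lipschitz map. For $d\le5$ this happens only if $A$, $B$ are similar. For every $d\ge6$ there are orthogonal operators of finite order that are bi-Lipschitz conjugate but not similar.
\end{cor}

\begin{proof}
Lyapunov similarity is vacuous here, so the first assertion follows from Lemma \ref{lem52} and Theorem \ref{thmA}. The second follows from Lemma \ref{lem52} and Proposition \ref{prop22}. For the third, take a six-dimensional nonlinear similarity of finite order \cite{CSSW}, add the identity on $\R^{d-6}$, and apply the first assertion.
\end{proof}

\begin{rem}
A bi-Lipschitz conjugacy between non-similar operators is differentiable almost everywhere, but never at $0$, since its derivative there would be a similarity. In this sense the regularity in Corollary \ref{cor61} is best possible. Whether Theorem \ref{thmB} holds for non-abelian groups without its assumption on four-dimensional fixed subspaces is not decided here.
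\end{rem}

\end{document}
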